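\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\tO}{\widetilde\Omega}
\newcommand{\hD}{\widehat D}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}

\title{\bf Exact Boundary Control of Two-dimensional Vortex Patches}
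\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Euler equations in a smooth bounded planar domain, for vorticities made of finitely many, possibly nested, patches. The only control is the normal velocity on an arbitrarily small open part of the boundary, and no vorticity enters or leaves the domain. We prove exact controllability between real-analytic configurations in any positive time. During the transfer, the interfaces can follow any prescribed area-preserving path with arbitrary accuracy. We also show that analyticity is necessary, and so determine the reachable set of every analytic configuration. Only approximate controllability was known, even for one passive curve in an irrotational fluid. The proof steers the complexification of the interfaces into the control region while the interfaces themselves barely move. It combines polynomial convexity, Lie brackets of harmonic fields, and an implicit-function argument in a Banach algebra of analytic functions.
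\end{abstract}

\tableofcontents

\section{Introduction}

A vortex patch is a solution of the planar Euler equations whose vorticity is constant in a moving region and zero outside. Such solutions are global by the theory of Yudovich~\cite{Yu}, and a smooth interface remains smooth by the theorems of Chemin~\cite{Ch} and Bertozzi and Constantin~\cite{BC}. Small patches move like point vortices, but a patch also has a shape, and hence infinitely many degrees of freedom.

This paper asks whether all these degrees of freedom can be prescribed \emph{exactly} by blowing and suction through a small part of the wall. The injected fluid carries no vorticity and the patches must stay inside the domain. The control therefore reaches them only through a harmonic velocity field generated at a positive distance.

Exact boundary controllability of the Eulerian velocity is due to Coron~\cite{Co} in two dimensions and to Glass~\cite{Gl} in three. See~\cite{HLZ,LLWZ} for the recent solution of the corresponding viscous problem with no-slip walls. The inviscid proofs flush the initial vorticity out of the domain and let new vorticity in, which is forbidden here. With zero incoming vorticity, exact results are known for finite-dimensional states. Glass, Kolumb\'an and Sueur~\cite{GKS} control an immersed rigid body, and Ammari, Hmidi and Yang~\cite{AHY} control systems of point vortices. In the stationary theorem of~\cite{AHY}, Runge approximation brings the vortices near their targets, and finitely many harmonic corrections remove the remaining error. That scheme is our starting point.

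The control of a material curve is the problem of Lagrangian controllability. Glass and Horsin~\cite{GH10} proved that a Jordan curve, or the boundary of a vortex patch, can be driven arbitrarily close to any homotopic curve enclosing the same area. They also observed that exact controllability fails in the smooth class, because an analytic curve in an irrotational region stays analytic. The subsequent results for incompressible fluids~\cite{GH12,HK,LSZ,HLS} are likewise approximate. The exact Lagrangian results that we know of~\cite{Ho,KSV} are local and concern one space dimension, where a material interval is described by two numbers.

Our first contribution is an exact controllability theorem for analytic interfaces. It is global, it holds in any time, it allows any number of nested interfaces, and it includes the tracking of a prescribed path. Our second contribution is the description of the reachable set. Starting from an analytic configuration, the only obstructions are the areas, the nesting pattern and the analyticity noticed by Glass and Horsin.

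We assume throughout that
\begin{equation}\tag{H}\label{H}
\begin{gathered}
\Omega\subset\R^2\text{ is bounded and connected, with smooth boundary }\partial\Omega=\Gamma_0\sqcup\dots\sqcup\Gamma_m,\\
\Sigma\subset\partial\Omega\text{ is nonempty and relatively open,}
\end{gathered}
\end{equation}
where $\Gamma_0$ is the outer component. The set $\Sigma$ need not meet every component.

\subsection{Formulation of the system}

We identify $\R^2$ with $\C$ and write $\T$ for the unit circle.

\begin{definition}
A \emph{contour system} is a tuple $\bm\gamma=(\gamma_1,\dots,\gamma_N)$ of disjoint smooth Jordan curves whose interiors $D_j$ satisfy $\overline{D_j}\subset\Omega$. It is \emph{analytic} if every $\gamma_j$ is a regular real-analytic curve. We write $j\prec l$ if $\gamma_j\subset D_l$, and call this relation the \emph{nesting} of $\bm\gamma$.
\end{definition}

Fix real numbers $\kappa_1,\dots,\kappa_N$ and $\mathscr C_1,\dots,\mathscr C_m$. The value $\kappa_j=0$ is allowed and describes a passive curve. A contour system and a function $g$ of zero mean on $\partial\Omega$ determine a unique velocity field by
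\begin{equation}\label{divcurl}
\operatorname{div}u=0,\qquad \operatorname{curl}u=\sum_{j=1}^N\kappa_j\mathbf 1_{D_j},\qquad u\cdot n|_{\partial\Omega}=g,\qquad \int_{\Gamma_\nu}u\cdot\tau=\mathscr C_\nu\quad(1\le\nu\le m).
\end{equation}
If $z_j(t,\cdot):\T\to\gamma_j(t)$ is a parametrization by fluid particles, the equation of motion is
\begin{equation}\label{motion}
\partial_tz_j=u(t,z_j),\qquad 1\le j\le N.
\end{equation}

\subsection{Boundary control}

A \emph{control} on $[0,T]$ is a function $g\in C_c^\infty((0,T)\times\Sigma)$ with $\int_{\partial\Omega}g(t,\cdot)=0$ for all $t$. A \emph{patch solution} is a family of contour systems $\bm\gamma(t)$ with regular parametrizations $z_j\in C^1([0,T];C^\infty(\T))$ satisfying \eqref{divcurl}--\eqref{motion}.

\begin{remark}
A patch solution is a Lipschitz solution of the Euler equations. Indeed, the vorticity is transported, so $\partial_tu+u\cdot\nabla u$ is curl-free. Its circulations vanish because the $\mathscr C_\nu$ are constant and the vorticity is zero near $\partial\Omega$. Hence it is a gradient.

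The solution is determined by $\bm\gamma(0)$ and $g$. The difference $v=u_1-u_2$ of two solutions satisfies
\[
\frac{\mathrm d}{\mathrm dt}\|v\|_{L^2(\Omega)}^2\le 2\|\nabla u_2\|_{L^\infty}\|v\|_{L^2(\Omega)}^2+\|g\|_{L^\infty}\|v\|_{L^2(\partial\Omega)}^2 .
\]
It is tangent to $\partial\Omega$, and divergence-free and curl-free in a fixed collar of $\partial\Omega$. Thus $\|v\|_{L^2(\partial\Omega)}\le C\|v\|_{L^2(\Omega)}$, and Gronwall's lemma gives $v=0$.
\end{remark}

\subsection{Main results}

The precise versions of the following statements are Theorems~\ref{thm:main} and~\ref{thm:reach}.

\begin{theorem}[Exact controllability, rough statement]
Let $T>0$, and consider a smooth path of contour systems on $[0,T]$ with constant areas and analytic endpoints. There is a control whose patch solution has exactly the same endpoints and stays, at all times, as close as desired to the path in any given $C^k$ norm.
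\end{theorem}

\begin{theorem}[Reachable set, rough statement]
In any time $T>0$, the contour systems that can be reached from an analytic one are exactly the analytic systems with the same areas and the same nesting.
\end{theorem}

When all $\kappa_j$ and $\mathscr C_\nu$ vanish, this is exact Lagrangian controllability of analytic curves by a potential flow that starts and ends at rest.

The difficulty is that a remote control is very strongly smoothing. Its velocity field is holomorphic in all of $\Omega$, whereas the error left by approximate control is analytic only in a thin complex neighborhood of the interface. Further Runge approximations reduce the error, but give no bound on the control that would allow an iteration to converge.

We therefore take as the state the holomorphic extension of each parametrization to a fixed annulus $1/R\le|\zeta|\le R$. We call the image of the circle $|\zeta|=R$ its edge. A layer of sources placed \emph{on the edge} acts on the state with no smoothing at all. Such a layer is a legitimate control if it lies outside the fluid, behind $\Sigma$. We show that the edge can be drawn out in a thin finger that passes through $\Sigma$, while the real curve moves as little as we wish. Rotating the parameter then carries every point of the edge past the sources. Along this motion the linearized endpoint map is the identity plus a compact operator, and the ordinary implicit function theorem applies.

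Several tools come from elsewhere. The finger is a variant of the conformal maps used by Forstneri\v c and Wold~\cite{FW} to expose boundary points of Riemann surfaces. The realization of an isotopy of polynomially convex sets by polynomial flows follows the method of Anders\'en and Lempert~\cite{AL} and Forstneri\v c and Rosay~\cite{FR}. Runge approximation and fast time rescaling are used as in~\cite{Co,GH10,AHY}.

Section~\ref{s:dyn} writes the dynamics as an ordinary differential equation in a Banach algebra. Section~\ref{s:approx} shows that harmonic flows approximate every area-preserving path of states. Section~\ref{s:exact} proves exact controllability, and Section~\ref{s:reach} identifies the reachable set. The classical results that we quote are stated in Appendix~\ref{s:app}.

\section{Complexified contour dynamics}\label{s:dyn}

We describe a vector field $u$ by its complex velocity $\bar u$, which is holomorphic where $u$ is divergence-free and curl-free. Smoothness of maps between Banach spaces is meant in the real Fr\'echet sense.

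\subsection{Analytic parametrizations and Cauchy integrals}

For $r>1$, let $A_r=\{1/r\le|\zeta|\le r\}$, and let $\cH_r$ be the space of bounded holomorphic functions in its interior. Fix $R>1$ and put $A=A_R$ and $C_R=\{|\zeta|=R\}$. Define
\[
X=\Big\{z=\sum_{n\in\mathbb Z}c_n\zeta^n:\ \sum_n(1+|n|)R^{|n|}|c_n|<\infty\Big\},\qquad
W=\Big\{\mu=\sum_{n\in\mathbb Z}c_n\eta^n:\ \sum_n(1+|n|)R^{n}|c_n|<\infty\Big\}.
\]
These are Banach algebras of functions on $A$ and on $C_R$. The characters of $X$ are the evaluations at points of $A$, so the spectrum of $z$ is $z(A)$. The space $X$ embeds in $C^1(A)$, in $W$ and in every $C^k(\T)$, and $W$ contains $C^\infty(C_R)$. For $r>R$, the inclusion $\cH_r\subset X$ is compact, and differentiation is bounded from $\cH_r$ to $X$. We set
\[
z^\sharp(\zeta)=\overline{z(1/\bar\zeta)},\qquad \Re z=\tfrac12(z+z^\sharp),\qquad X_\R=\{z\in X:z^\sharp=z\}.
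\]
The map $\sharp$ is an antilinear multiplicative isometry of $X$. On $\T$ we have $z^\sharp=\bar z$ and $\Re z=\RE z$.

We call $z\in X$ \emph{conformal} if it is injective on $A$, its derivative has no zero on $A$, and $z|_\T$ is positively oriented. This is an open condition. We then write $D(z)$ for the interior of the curve $z(\T)$, and $\hD(z)=D(z)\cup z(A)$ for the closed Jordan domain bounded by the \emph{edge} $z(C_R)$. For $\mu\in W$, let
\[
\mathcal C[z,\mu](y)=\frac1{2\pi\ii}\oint_{C_R}\frac{\mu(\eta)z'(\eta)}{z(\eta)-y}\dd\eta,\qquad y\notin z(\supp\mu).
\]

\begin{lemma}\label{lem:smooth}
The following maps take values in $X$ and are smooth.
\begin{enumerate}[label=(\roman*)]
\item $(f,z)\mapsto f\circ z$, for $O\subset\C$ open, $f\in H^\infty(O)$ and $z(A)\subset O$.
\item $z\mapsto S[z]$, for $z$ conformal, where
\[
S[z](\zeta)=\frac1{4\pi}\oint_\T\frac{z^\sharp(\zeta)-z^\sharp(\eta)}{z(\zeta)-z(\eta)}\,z'(\eta)\dd\eta .
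\]
\item $(z,\mu)\mapsto\mathcal C[z,\mu]\circ z$, for $z$ conformal and $\mu\in W$. The values on $C_R$ are the limits from inside.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) This follows from the formula $f\circ z=\frac1{2\pi\ii}\oint f(y)(y-z)^{-1}\dd y$ of the holomorphic functional calculus.

(ii) Let $\delta_\eta z=(z-z(\eta))/(\zeta-\eta)$. Summing a geometric series gives $\|\delta_\eta\zeta^n\|_X\le C\|\zeta^n\|_X$, uniformly for $n\in\mathbb Z$ and $\eta$ near $\T$. So $\delta_\eta$ is a bounded operator on $X$, holomorphic in $\eta$ near $\T$. If $z$ is conformal, $\delta_\eta z$ has no zero on $A$ and is invertible in $X$. The integrand $\delta_\eta(z^\sharp)(\delta_\eta z)^{-1}z'(\eta)$ is therefore smooth in $z$, uniformly in $\eta\in\T$.

(iii) Put $G=\mathcal C[z,\mu]\circ z$. For $1/R\le|\zeta|<R$, an integration by parts gives
\[
G'(\zeta)=\frac{z'(\zeta)}{2\pi\ii}\oint_{C_R}\frac{\mu'(\eta)K(\eta,\zeta)}{\eta-\zeta}\dd\eta,\qquad K(\eta,\zeta)=\frac{\eta-\zeta}{z(\eta)-z(\zeta)}.
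\]
Let $X_2$ be the Banach algebra of series $\sum c_{ab}\eta^a\zeta^b$ with norm $\sum|c_{ab}|R^{|a|+|b|}$. Its characters are the evaluations on $A\times A$. The divided difference of $\zeta^n$ has norm at most $|n|R^{|n|+1}$ in $X_2$. Hence $z\mapsto1/K$ is a bounded linear map from $X$ to $X_2$, and $K\in X_2$ depends smoothly on the conformal map $z$.

If $\mu'=\sum\nu_n\eta^n$, then
\[
\frac1{2\pi\ii}\oint_{C_R}\frac{\mu'(\eta)\eta^a\zeta^b}{\eta-\zeta}\dd\eta=\zeta^b\sum_{n+a\ge0}\nu_n\zeta^{n+a}.
\]
In the algebra with norm $\sum R^{|n|}|c_n|$, the right-hand side has norm at most $R^{|a|+|b|}\sum R^n|\nu_n|$. Thus $G'$ belongs to this algebra and is a bounded trilinear function of $(z',\mu',K)$. Since $G(1)$ is also smooth in $(z,\mu)$, the claim follows.
\end{proof}

\subsection{Sources behind the control region}

Choose an open arc $\Sigma_*\Subset\Sigma$. Push $\partial\Omega$ outward along the normal by a small smooth function that is positive on $\Sigma_*$ and zero elsewhere. This gives a smooth domain $\tO\supset\Omega$, and we put
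\[
B=\tO\setminus\overline\Omega,\qquad \widetilde\Sigma=\partial\tO\setminus\partial\Omega .
\]
The set $B$ is open and connected. A holomorphic function $f$ on $\Omega$ is \emph{admissible} if $\bar f=\nabla\Phi$, with $\Phi\in C^\infty(\overline\Omega;\R)$ and $\partial_n\Phi=0$ on $\partial\Omega\setminus\Sigma_*$. The real vector space
\[
\cR=\big\{\overline{\nabla\Phi}:\ \Phi\in C^\infty(\overline{\tO};\R),\ \Delta\Phi=0,\ \partial_n\Phi\in C_c^\infty(\widetilde\Sigma)\big\}
\]
consists of admissible functions that are holomorphic in $\tO$.

Let $O$ be $\Omega$ or $\tO$, and let $f$ be holomorphic near $\partial O$, with $\bar f$ of zero total flux through $\partial O$. We set $\Pi_Of=\overline{\nabla\Phi}$, where $\Delta\Phi=0$ in $O$ and $\partial_n\Phi=-\bar f\cdot n$. This is a continuous real-linear operator, and the field with complex velocity $f+\Pi_Of$ is tangent to $\partial O$.

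Fix a smooth Jordan domain $U\Subset\tO$ that meets $B$, and a point $q\in B\setminus\overline U$. For $z$ conformal and $\mu\in W$ with $z(\supp\mu)\subset B$, define
\[
F[z,\mu]=f+\Pi_{\tO}f,\qquad f(y)=\frac1{2\pi\ii}\oint_{C_R}\mu(\eta)z'(\eta)\Big(\frac1{z(\eta)-y}-\frac1{q-y}\Big)\dd\eta .
\]
Since $B$ is connected, $f$ has zero integral over every closed curve in $\C\setminus B$. So $\Pi_{\tO}f$ is well defined, and $F[z,\mu]$ is admissible. The difference $F[z,\mu]-\mathcal C[z,\mu]$ extends to an element of $H^\infty(U)$ that depends smoothly on $(z,\mu)$.

\subsection{The drift}

\begin{definition}
A \emph{state} is a tuple $\bm z\in X^N$ of conformal maps with $\hD(z_j)\subset U$, such that the curves $z_j(\T)$ form a contour system $\bm\gamma(\bm z)$ and
\begin{equation}\label{sep}
z_j(A)\cap\overline{D(z_l)}=\varnothing\qquad\text{whenever }j\ne l\text{ and }j\not\prec l.
\end{equation}
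The state is \emph{thin} if the sets $z_j(A)$ are pairwise disjoint and contained in $\Omega$.
\end{definition}

The velocity induced by the patches has to be continued analytically from $z_j(\T)$ to $z_j(A)$. For a state that is not thin, this continuation may meet the image vorticity behind $\Sigma$, or the edge of a surrounding curve. Inside $B$, both singularities can be cancelled by admissible fields. The following cutoffs do this.

A \emph{screen} on $[0,L]$ consists of smooth real functions $\theta$ on $[0,L]$ and $\chi_1,\dots,\chi_N$ on $[0,L]\times C_R$. A state $\bm z$ is \emph{compatible} with it at time $t$ if the following hold.
\begin{enumerate}[label=(C\arabic*)]
\item If $t\in\supp(1-\theta)$, then $z_j(A)\subset\Omega$ for all $j$.
\item If $(t,\eta)\in\supp\chi_l$, then $z_l(\eta)\in B$, and $z_l(\eta)\notin z_j(A)$ for all $j\ne l$ with $j\not\prec l$.
\item If $(t,\eta)\in\supp(1-\chi_l)$, then $z_l(\eta)\notin z_j(A)$ for all $j\prec l$.
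\end{enumerate}
Compatible pairs $(t,\bm z)$ form an open subset of $[0,L]\times X^N$. Thin states are compatible with the zero screen.

By the Cauchy--Pompeiu formula, the complex velocity induced in the plane by the vorticity $\mathbf 1_{D(z_l)}$ is
\[
k_l(y)=\frac1{4\pi}\oint_{z_l(\T)}\frac{\bar y-\bar x}{y-x}\dd x .
\]
Put $k=\sum\kappa_lk_l$. Let $c_O$ be the complex velocity of the divergence-free and curl-free field in $O$ that is tangent to $\partial O$ and has circulations $\mathscr C_\nu$. For a compatible pair, define on $\overline\Omega$
\begin{equation}\label{drift}
d[t,\bm z]=k+\theta\,(\Pi_{\tO}k+c_{\tO})+(1-\theta)(\Pi_\Omega k+c_\Omega)-\frac\ii2\sum_l\kappa_lF[z_l,\chi_lz_l^\sharp].
\end{equation}
Its conjugate solves \eqref{divcurl} for the system $\bm\gamma(\bm z)$, with a normal velocity that is smooth and supported in $\overline{\Sigma_*}$. This normal velocity depends smoothly on $(t,\bm z)$ and vanishes when the screen does.

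\begin{proposition}\label{prop:drift}
There is a smooth map $\mathcal D$ from the set of compatible pairs to $X^N$ such that $\mathcal D_j(t,\bm z)=\overline{d[t,\bm z]}\circ z_j$ on $\T$.
\end{proposition}

\begin{proof}
It suffices to extend $d\circ z_j$ from $\T$ to an element of $X$, smoothly in $(t,\bm z)$, and then apply $\sharp$. Lemma~\ref{lem:smooth}(i) and (C1) handle the terms $\Pi_Ok$, $c_O$ and $F-\mathcal C$. It remains to treat
\[
k_l-\tfrac\ii2\,\mathcal C[z_l,\chi_lz_l^\sharp]
\]
for each $l$. If $l=j$, then $k_j\circ z_j=S[z_j]$ on $\T$, and parts (ii) and (iii) of the lemma apply. If $l\ne j$ and $j\not\prec l$, both terms are holomorphic near $z_j(A)$, by \eqref{sep} and (C2).

Finally let $j\prec l$. Moving the contour from $\T$ to $C_R$ gives $k_l(y)=\frac\ii2(\mathcal C[z_l,z_l^\sharp](y)-\bar y)$ for $y\in D(z_l)$. The required extension is therefore
\[
\tfrac\ii2\big(\mathcal C[z_l,(1-\chi_l)z_l^\sharp]\circ z_j-z_j^\sharp\big),
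\]
and the Cauchy integral is holomorphic near $z_j(A)$ by (C3). In the last two cases the kernels are nonsingular, so the integrals are smooth in $(t,\bm z)$ and part (i) of the lemma applies.
\end{proof}

\section{Harmonic approximation in the complex domain}\label{s:approx}

A \emph{path of states} is a continuous map $\bm z:[0,L]\to\cH_r^N$, for some $r>R$, such that every $\bm z(t)$ is a state and every area $|D(z_j(t))|$ is constant. We show that polynomial complex velocities can follow any such path approximately. The approximation holds on the whole annulus, which is what allows us to move the edges.

\subsection{Localized Runge approximation}

The next lemma is a special case of known results, see~\cite{GH10,AHY}. We include its short proof.

\begin{lemma}\label{lem:runge}
Every holomorphic polynomial is a uniform limit on $U$ of elements of $\cR$.
\end{lemma}

\begin{proof}
Let $K\subset\tO$ be a closed smooth Jordan domain with $\overline U$ in its interior. Let $\lambda$ be a real measure on $K$ that annihilates all the potentials $\Phi$ in the definition of $\cR$. These include the constants, so we can solve $\Delta\psi=\lambda$ in $\tO$ with $\partial_n\psi=0$. Green's formula gives $\int_{\widetilde\Sigma}\psi\,\partial_n\Phi=0$ for all $\Phi$. Hence $\psi$ is constant on $\widetilde\Sigma$, and we may take the constant to be zero.

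By unique continuation from the Cauchy data, $\psi=0$ in the connected set $\tO\setminus K$. Thus $\lambda=\Delta\psi$ annihilates all harmonic polynomials. By the Hahn--Banach theorem, these are uniform limits on $K$ of potentials $\Phi$, and the gradients converge uniformly on $U$.
\end{proof}

\subsection{Polynomial convexity of the complexified contours}

We use coordinates $(z,w)$ on $\C^2$. The physical plane is $\{w=\bar z\}$, the fixed set of the involution $\sigma(z,w)=(\bar w,\bar z)$. Given a state, put $Z_j=(z_j,z_j^\sharp)$. Then $Z_j(1/\bar\zeta)=\sigma Z_j(\zeta)$.

\begin{lemma}\label{lem:convex}
Let $\bm z$ be a state whose components extend holomorphically beyond $A$. The annuli $M_j=Z_j(A)$ are pairwise disjoint, and their union $M$ is polynomially convex.
\end{lemma}

\begin{proof}
Let $j\ne l$, ordered so that $j\not\prec l$, and suppose $Z_j(\zeta)=Z_l(\eta)$. Applying $\sigma$ if necessary, we may assume $|\eta|\le1$. Then $z_j(\zeta)\in\overline{D(z_l)}$, contrary to \eqref{sep}.

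Let $M'\supset M$ be the disjoint union of slightly wider embedded annuli. The polynomial hulls satisfy $\widehat M=\widehat{\partial M}\subset\widehat{\partial M'}$. By Theorem~\ref{thm:stolz}, $\widehat M\setminus\partial M$ is an analytic curve in $\C^2\setminus\partial M$. The open annuli of $M$ are among its irreducible components. Suppose that it has another one, $V$.

Choose a neighborhood $\mathcal N$ of $\partial M$ that meets $M'$ in disjoint two-sided collars of the circles of $\partial M$, and avoids $\partial M'$. By Theorem~\ref{thm:stolz} again, $\widehat{\partial M'}\cap\mathcal N$ is an analytic curve. The collars are irreducible components of it, and the other components meet $\partial M$ in a finite set. Consequently $V\cap\mathcal N$ is a union of half-collars and of some of these other components, the latter with their points on $\partial M$ removed. No half-collar lying in $M$ occurs, since it belongs to a component different from $V$.

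For every circle of $\partial M$ whose other half-collar lies in $V$, add to $\overline V$ the closed half of $M_j$ between this circle and $Z_j(\T)$. The resulting compact set is an analytic curve outside $\bigcup_jZ_j(\T)$. The pluriharmonic functions $\RE(z-w)$ and $\IM(z+w)$ vanish on $\bigcup_jZ_j(\T)$. By the maximum principle they vanish on the whole set. Thus the complex curve $V$ lies in the totally real plane $\{w=\bar z\}$, which is impossible.
\end{proof}

\subsection{Approximate tracking by harmonic flows}

\begin{proposition}\label{prop:track}
Let $\bm z$ be a path of states on $[0,L]$. There is $r>R$ with the following property. For every $\delta>0$, there is a polynomial $p(t,y)$ in $y$, with coefficients in $C_c^\infty((0,L);\C)$, such that the solution of
\begin{equation}\label{poly}
\dot x_j=\big(p(t,x_j)\big)^\sharp,\qquad \bm x(0)=\bm z(0),
\end{equation}
exists on $[0,L]$ and is $\delta$-close to $\bm z$ in $C([0,L];\cH_r^N)$.
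\end{proposition}

\begin{proof}
By compactness, we can choose $r>R$ such that $\bm z$ is still a path of states when $R$ is replaced by $r$. We may assume that it is smooth in $t$. To arrange this, mollify in $t$, add a small fixed term to restore the initial value, and multiply each component by the positive factor, close to $1$, that restores its area. Let $M_t=\bigcup_jZ_j(t,A_r)$. This set is polynomially convex by Lemma~\ref{lem:convex}.

\medskip\noindent\textbf{Step 1: A holomorphic Hamiltonian.}
For a holomorphic function $H(z,w)$, let $V_H=(2\ii\,\partial_wH,-2\ii\,\partial_zH)$. If $H$ is real on the physical plane, $V_H$ restricts there to $\nabla^\perp H$.

Write $w_j=z_j^\sharp$. The period over $\T$ of the holomorphic form $(\dot z_j\dd w_j-\dot w_j\dd z_j)/2\ii$ is, up to sign, the time derivative of the area, and so it is zero. Let $h_j(t,\zeta)$ be the primitive of this form that vanishes at $\zeta=1$. Near $Z_j(t,A_r)$, define
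\[
H_t(z,w)=h_j(t,\zeta)+\frac{\dot z_j(t,\zeta)}{2\ii}\big(w-w_j(t,\zeta)\big),\qquad\text{where }z=z_j(t,\zeta).
\]
On the annulus, $2\ii\,\partial_wH_t=\dot z_j$. Differentiating $H_t\circ Z_j=h_j$ in $\zeta$ then gives $-2\ii\,\partial_zH_t=\dot w_j$. Thus $V_{H_t}\circ Z_j=\dot Z_j$. By the symmetry of $Z_j$, the function $\overline{H_t\circ\sigma}$ has the same property.

\medskip\noindent\textbf{Step 2: A real polynomial Hamiltonian.}
Every $t_0$ has a neighborhood $J$ in $[0,L]$ with the following property. There is a polynomially convex compact set that contains all $M_t$, $t\in J$, in its interior, and near which $H_t$ is holomorphic and continuous in $t\in J$. Fix a finite cover by such intervals. Theorem~\ref{thm:ow} and a partition of unity in $t$ give $\rho>0$ and, for every $\delta'>0$, a polynomial $P_t(z,w)$ with smooth coefficients such that
\[
|P_t-H_t|\le\delta'\quad\text{on the $\rho$-neighborhood of }M_t .
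\]
Replace $P_t$ by $\frac12(P_t+\overline{P_t\circ\sigma})$, which is real on the physical plane. By the Cauchy estimates, $V_{P_t}\circ Z_j=\dot Z_j+O(\delta')$. Moreover, $DV_{P_t}$ is bounded on the $\rho/2$-neighborhood of $M_t$, independently of $\delta'\le1$. By Gronwall's lemma, the trajectory of $V_{P_t}$ from $Z_j(0,\zeta)$ stays $O(\delta')$-close to $Z_j(t,\zeta)$, uniformly for $\zeta\in A_r$.

\medskip\noindent\textbf{Step 3: Lie brackets.}
For holomorphic polynomials $P$ and $Q$, the Poisson bracket of $\RE P$ and $\RE Q$ is $\IM(P'\overline{Q'})$. With $P'=\ii cz^a$ and $Q'=z^b$, it equals $\RE(cz^a\bar z^b)$. These functions span the real polynomials. Hence $V_{P_t}$ is a finite sum $\sum_\nu c_\nu(t)[V_\nu,V_\nu']$, where the $c_\nu$ are smooth and real, and $V_\nu,V'_\nu$ come from real harmonic polynomials. Such fields are exactly those of the form
\[
\big(\overline{p(\bar w)},\,p(z)\big),\qquad p\text{ a polynomial}.
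\]
By Theorem~\ref{thm:lie}, the trajectories of Step 2 are uniform limits of trajectories of fields of this form, with $p$ depending smoothly on $t$. Cutting off $p$ in short enough intervals near $0$ and $L$ changes them arbitrarily little. They are holomorphic in $\zeta$, and the flow commutes with $\sigma$. They are therefore of the form $(x_j,x_j^\sharp)$, where $\bm x$ solves \eqref{poly}.
\end{proof}

\section{Exact boundary control}\label{s:exact}

\begin{theorem}[Exact controllability]\label{thm:main}
Assume \eqref{H} and let $T>0$. Let $\bm z^\circ\in C^\infty([0,T]\times\T)^N$ be a regular parametrization of contour systems $\bm\gamma^\circ(t)$. Suppose that each curve encloses a constant area, and that $\bm\gamma^\circ(0)$ and $\bm\gamma^\circ(T)$ are analytic. Then, for all $k\ge1$ and $\delta>0$, there are a control $g\in C_c^\infty((0,T)\times\Sigma)$ and a patch solution $\bm\gamma(t)$ of \eqref{divcurl}--\eqref{motion} such that
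\[
\bm\gamma(0)=\bm\gamma^\circ(0),\qquad \bm\gamma(T)=\bm\gamma^\circ(T).
\]
Moreover, for all $j$ and $t\in[0,T]$, the curve $\gamma_j(t)$ has a parametrization that is $\delta$-close to $z_j^\circ(t,\cdot)$ in $C^k(\T)$.
\end{theorem}

\noindent\textbf{Strategy of the proof.}
Section~\ref{s:approx} brings the state close to a parametrization $\bm b$ of the target, so the main task is a local exact result near $\bm b$. We build a model loop at $\bm b$ along which every point of every edge visits $B$. We show that sources on the edges, together with finitely many fields from $\cR$, control the linearized problem along this loop. We then replace the loop by a nearby harmonic flow. The Runge error and the drift, which is small after rescaling time, enter as parameters in the implicit function theorem.

In the next three subsections, $\bm b$ is a thin state that extends holomorphically beyond $A$, and $k$ and $\delta$ are fixed.

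\subsection{Construction of the model dynamics}

The first lemma is a version with parameters of \cite[Lemma 2.1]{FW}, and uses the same thin-strip construction.

\begin{lemma}\label{lem:finger}
Let $z$ be conformal and holomorphic beyond $A$. Let $\ell$ be a smooth simple arc that meets $\hD(z)$ only at its initial point, transversally. Let $V$ be a neighborhood of $\hD(z)\cup\ell$, let $V'$ be a neighborhood of the final point of $\ell$, and let $\delta'>0$. There is a path of conformal maps $(z_t)_{0\le t\le1}$, continuous in $\cH_r$ for some $r>R$, such that $z_0=z$ and
\[
|D(z_t)|=|D(z)|,\qquad \hD(z_t)\subset V,\qquad \|z_t-z\|_{C^k(A\cap\{|\zeta|\le1\})}<\delta',\qquad \hD(z_1)\cap V'\ne\varnothing .
\]
\end{lemma}

\begin{proof}
Let $G$ be the interior of $\hD(z)$. A homeomorphism of the plane carries $G$ to the unit disc $\mathbb D$ and $\ell$ to the segment $[1,2]$. For small $\lambda>0$, let $G_t^\lambda$ be the preimage of
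\[
\mathbb D\cup\big((0,(2+\lambda)t)\times(-\lambda,\lambda)\big),\qquad 0\le t\le1 .
\]
These domains are simply connected and lie in a fixed compact subset of the interior of $V$. The domain $G_1^\lambda$ contains the final point of $\ell$. Let $\psi_t^\lambda:G\to G_t^\lambda$ be the conformal map that fixes a chosen point of $G$ and has positive derivative there. Then $\psi_0^\lambda$ is the identity. By Theorem~\ref{thm:kernel}, $\psi_t^\lambda$ is continuous in $t$, and it tends to the identity as $\lambda\to0$, uniformly in $t$. Both statements refer to locally uniform convergence in $G$.

Take $\lambda$ small. Then take $\vartheta<1$ so close to $1$ that $\psi_1^\lambda(z(\vartheta C_R))$ surrounds the final point of $\ell$. Follow first the maps $z(s\zeta)$, with $s$ decreasing from $1$ to $\vartheta$, and then the maps $\psi_t^\lambda(z(\vartheta\zeta))$. They are holomorphic and injective in a common neighborhood of $A$. As $\lambda\to0$ and $\vartheta\to1$, they converge to $z$ uniformly near $A\cap\{|\zeta|\le1\}$. Multiply each by the positive factor that restores the area. These factors tend uniformly to $1$, so all the conclusions hold.
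\end{proof}

If $\gamma_j$ is surrounded by other curves, its finger has to cross their edges. We make the crossings take place in $B$, where a screen permits them.

\begin{proposition}\label{prop:expose}
For each $j$, there are a path of states $\bm z(t)$ from $\bm b$ to a state $\bm z^*$, and a screen compatible with $\bm z(t)$ at each time $t$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The screen is zero near the initial time and independent of $t$ near the final time, and $\chi_j\equiv0$.
\item $\|z_l(t)-b_l\|_{C^k(\T)}<\delta/2$ for all $l$ and $t$.
\item For some nontrivial closed arc $I\subset C_R$, the set $z_j^*(I)$ lies in $B$ and avoids $z_l^*(A)$ for all $l\ne j$.
\end{enumerate}
\end{proposition}

\begin{proof}
List $j$ and the indices of all curves surrounding $\gamma_j$ as $j=j_s\prec\dots\prec j_1$. We change the screen only in the interior of time intervals on which the state is at rest. First raise $\theta$ from $0$ to $1$. Step $n$ will deform the component $j_n$ alone, and will produce an open disc $B_n\subset B\cap U$ such that
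\begin{equation}\label{Bn}
B_n\cap z_{j_n}(C_R)\ne\varnothing,\qquad B_n\cap\hD(z_l)=\varnothing\quad(l\ne j_n).
\end{equation}

\medskip\noindent\textbf{Choice of the arc.}
For $n=1$, let $B_1$ be any disc in $B\cap U$. The union of the $\hD(b_l)$ consists of finitely many disjoint closed Jordan domains, so its complement in $U$ is connected. Choose in this complement an arc $\ell$ from the edge of $b_{j_1}$ to the center of $B_1$.

Let $n\ge2$, and write $j'=j_{n-1}$. Raise $\chi_{j'}$ from zero to a function that is supported in $z_{j'}^{-1}(B_{n-1})$ and equal to $1$ on an open arc $I'$. By \eqref{Bn}, this preserves compatibility. The components $l\prec j'$ have not moved, and their sets $\hD(z_l)$ lie in $D(z_{j'})$. Choose an arc $\ell$ that starts on the edge of $z_{j_n}$ and runs in the interior of $\hD(z_{j'})$, outside these sets. Let it cross the edge of $z_{j'}$ once, at a point of $z_{j'}(I')$, and end shortly afterwards without leaving $B_{n-1}$. Let $B_n\subset B_{n-1}\setminus\hD(z_{j'})$ be a disc centered at its final point.

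In both cases, the compact set $\hD(z_{j_n})\cup\ell$ lies in $U$ and avoids
\begin{enumerate}[label=(\alph*)]
\item $\overline{D(z_l)}$, for every $l\ne j_n$ with $l\not\prec j_n$ and $j_n\not\prec l$;
\item $z_{j_a}(\supp(1-\chi_{j_a}))$, for every $a<n$.
\end{enumerate}
Indeed, for $n=1$, for $l\prec j'$ in (a), and for $a=n-1$ in (b), this follows from the choice of $\ell$. In the remaining cases, we use that the compact set lies in $\hD(z_{j'})\cup B_{n-1}$. The set $\hD(z_{j'})$ avoids (a) by \eqref{sep} and (b) by (C3), and $B_{n-1}$ avoids both by \eqref{Bn}.

\medskip\noindent\textbf{The deformation.}
Apply Lemma~\ref{lem:finger} to $z_{j_n}$ with $V'=B_n$. Take $V\subset U$ so small that it avoids the sets in (a) and (b) and does not contain $B_n$. The final set $\hD(z_{j_n})$ meets $B_n$ without containing it, which gives \eqref{Bn}.

It remains to check \eqref{sep} and compatibility. For small $\delta'$, the curve $\gamma_{j_n}$ and the image of the inner half of $A$ move very little, and the image of the outer half lies outside $\gamma_{j_n}$. So $z_{j_n}(A)$ stays disjoint from $\hD(z_l)$ for $l\prec j_n$, and the conditions in \eqref{sep} that involve $\overline{D(z_{j_n})}$ persist. The other conditions that involve the moving component are given by (a) and (b). Choosing $\delta'<\delta/2$ gives (ii), and \eqref{Bn} with $n=s$ gives (iii).
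\end{proof}

We now define the \emph{model loop} $\bm z^{\rm m}$. For $j=1,\dots,N$ in turn, do the following.
\begin{enumerate}[label=(\arabic*)]
\item Follow the path and the screen of Proposition~\ref{prop:expose}.
\item Keep the screen and the other components fixed, and set $z_j^{\rm m}(t,\zeta)=z_j^*(e^{\ii t}\zeta)$ for $0\le t\le4\pi$.
\item Retrace (1) backwards.
\end{enumerate}
We call (2) the $j$-th rotation, and during it we measure time from its beginning. It changes neither $z_j(A)$ nor the edge, and $\chi_j=0$, so it preserves compatibility. We obtain a closed path of states on an interval $[0,L]$, and a compatible screen that vanishes near $0$ and $L$. Up to a rotation of the parameter, $z_l^{\rm m}(t)$ is always $\delta/2$-close to $b_l$ in $C^k(\T)$.

\subsection{The linearized problem}

The area-preserving normal displacements are described by the real Banach space
\[
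Y=\{\bm h\in X_\R^N:\ \text{every }h_j\text{ has zero mean on }\T\}.
\]
Let $h_j^+$ be the part of $h_j$ with positive powers of $\zeta$, so that $h_j=2\Re h_j^+$.

Choose a real $\beta\in C_c^\infty((0,4\pi))$ with $\sum_{n\in\mathbb Z}\beta(t+2\pi n)=1/2\pi$. Integrating a $2\pi$-periodic function against $\beta$ gives its mean. For each $j$, choose a real $\omega_j\in C^\infty(C_R)$ with mean $2$, supported in the corresponding arc $I$. During the $j$-th rotation, we associate with $\bm h\in Y$ the density
\[
\mu_j(t,\eta)=\beta(t)\,\omega_j(e^{\ii t}\eta)\,\frac{h_j^+(\eta)}{\eta\,\partial_\eta z_j^{\rm m}(t,\eta)}\in W.
\]
It is smooth in $t$, and bounded and linear in $\bm h$. The map $z_j^{\rm m}(t)$ sends its support into $z_j^*(I)$.

Let $\mathcal E$ be the real span of the fields that equal $\beta(t)\cos(nt+\alpha)\varphi(y)$ during one rotation and vanish at other times, where $n\ge1$, $\alpha\in\R$ and $\varphi\in\cR$. For $v=(\bm h,e)\in Y\times\mathcal E$ and $\bm z$ near $\bm z^{\rm m}(t)$, define the admissible function
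\[
Q[t,\bm z]v=\begin{cases}F[z_j,\mu_j(t)]+e(t)&\text{during the $j$-th rotation,}\\ 0&\text{outside the rotations.}\end{cases}
\]
When $e$ ranges over a finite-dimensional space, $(Q[t,\bm z]v)\circ z_l\in X$ is smooth in $(t,\bm z,v)$. This follows from Lemma~\ref{lem:smooth} and, for $l\ne j$, from Proposition~\ref{prop:expose}(iii).

Let $r>R$ be given by Proposition~\ref{prop:track} for the model loop. For $\bm z$ near $\bm z^{\rm m}$ in $C([0,L];\cH_r^N)$, set
\begin{equation}\label{Lambda}
(\Lambda[\bm z]v)_l=\int_0^L\Re\Big(\zeta z_l'(t)\,\big(Q[t,\bm z(t)]v\big)\circ z_l(t)\Big)\dd t .
\end{equation}
The integrand has zero mean on $\T$ by Cauchy's theorem in $D(z_l(t))$. Thus $\Lambda[\bm z]v\in Y$.

\begin{proposition}\label{prop:lin}
There is a finite-dimensional space $E\subset\mathcal E$ such that $\Lambda[\bm z]:Y\times E\to Y$ is surjective with finite-dimensional kernel, for all $\bm z$ close enough to $\bm z^{\rm m}$ in $C([0,L];\cH_r^N)$.
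\end{proposition}

\begin{proof}
For fixed $E$, the operator $\Lambda[\bm z]$ is norm continuous in $\bm z$. Surjective Fredholm operators form an open set, so we may assume $\bm z=\bm z^{\rm m}$.

\medskip\noindent\textbf{Step 1: The sources on the edge.}
During the $j$-th rotation,
\[
\zeta z_j'(\zeta)\,\mathcal C[z_j,\mu_j](z_j(\zeta))=\frac{\beta(t)}{2\pi\ii}\oint_{C_R}\omega_j(e^{\ii t}\eta)\,h_j^+(\eta)\,\frac\zeta\eta\,\frac{z_j'(\zeta)}{z_j(\eta)-z_j(\zeta)}\dd\eta .
\]
Since $z_j$ is injective near $A$, the last fraction differs from $1/(\eta-\zeta)$ by a function holomorphic near $A\times A$. After integration in $t$, the kernel $1/(\eta-\zeta)$ contributes
\[
\frac{\zeta}{2\pi\ii}\oint_{C_R}\frac{2h_j^+(\eta)}{\eta}\,\frac{\mathrm d\eta}{\eta-\zeta}=2h_j^+(\zeta),
\]
and applying $\Re$ gives $h_j$.

The other contributions to $\Lambda(\bm h,0)$ come from the holomorphic part of the kernel, from $F-\mathcal C$, and from the components $l\ne j$. Each is holomorphic on a fixed annulus strictly wider than $A$, and is bounded there by $C\|\bm h\|_Y$. Hence $\bm h\mapsto\Lambda(\bm h,0)$ is the identity plus a compact operator. Its range is closed and has finite codimension.

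\medskip\noindent\textbf{Step 2: The remaining directions.}
Let $e=\beta(t)\cos(nt+\alpha)\varphi$ act during the $j$-th rotation. The components $l\ne j$ are then at rest, so $(\Lambda(0,e))_l=0$. Write
\[
G=\Re\big(\zeta\,(z_j^*)'\,\varphi\circ z_j^*\big)=\sum_aG_a\zeta^a .
\]
Then
\[
(\Lambda(0,e))_j=\int\beta(t)\cos(nt+\alpha)\,G(e^{\ii t}\zeta)\dd t=\Re\big(e^{-\ii\alpha}G_n\zeta^n\big).
\]
We claim that $G_n\ne0$ for some $\varphi\in\cR$. Otherwise, by Lemma~\ref{lem:runge}, $G_n=0$ for $\varphi=P'$ and every polynomial $P$. In that case $G(e^{\ii s})=\partial_s\IM P(z_j^*(e^{\ii s}))$. So the $n$-th Fourier coefficient of $\IM P\circ z_j^*$ would vanish for every $P$, contrary to Theorem~\ref{thm:walsh}.

It follows that $\Lambda(0,\mathcal E)$ contains all Laurent polynomials in $Y$, which are dense. This space therefore maps onto the finite-dimensional cokernel of Step 1, and so does the image of some finite-dimensional $E\subset\mathcal E$.
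\end{proof}

\subsection{Endpoint correction}

\begin{proposition}[Local exact controllability]\label{prop:local}
There is $\varepsilon_0>0$ with the following property. Let $\bm a\in X^N$ satisfy $\|\bm a-\bm b\|<\varepsilon_0$ and $|D(a_j)|=|D(b_j)|$ for all $j$, and let $0<T_0<\varepsilon_0$. There is a control on $[0,T_0]$ whose patch solution goes from $\bm\gamma(\bm a)$ exactly to $\bm\gamma(\bm b)$. At all times, $\gamma_j(t)$ has a parametrization that is $\delta$-close to $b_j$ in $C^k(\T)$.
\end{proposition}

\begin{proof}
\textbf{The reference flow.}
Apply Proposition~\ref{prop:track} to the model loop. We obtain a polynomial $p$ and a solution $\bm x$ of \eqref{poly} with $\bm x(0)=\bm b$. We take it so close to $\bm z^{\rm m}$ that it is compatible with the screen, that Proposition~\ref{prop:lin} applies, and that the $C^k(\T)$ distance is less than $\delta/4$. Extend everything to $[0,2L]$ by
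\[
p(t,\cdot)=-p(2L-t,\cdot),\qquad \bm x(t)=\bm x(2L-t),\qquad Q=0\qquad(L\le t\le2L),
\]
and extend the screen evenly about $L$. Then $\bm x$ solves \eqref{poly} on $[0,2L]$, and $\bm x(2L)=\bm b$ exactly.

Consider in $X^N$ the equation
\begin{equation}\label{ode}
\dot z_j=\Big(\big(f(t)+Q[t,\bm z]v\big)\circ z_j\Big)^\sharp+\varepsilon\,\mathcal D_j(t,\bm z),\qquad \bm z(0)=\bm a,
\end{equation}
with parameters
\[
(v,\bm a,f,\varepsilon)\in(Y\times E)\times X^N\times C([0,2L];H^\infty(U))\times\R .
\]
At $(0,\bm b,p,0)$ the solution is $\bm x$. Near the graph of $\bm x$, the right-hand side is smooth in the state and the parameters, with derivatives continuous in $t$. For nearby parameters the solution therefore exists on $[0,2L]$, and is a $C^1$ function of them with values in $C([0,2L];X^N)$.

\medskip\noindent\textbf{The endpoint map.}
The inverse $b_j^{-1}$ is holomorphic near $b_j(A)$. For $z$ near $b_j$, we can thus define the smooth map
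\[
\Theta_j(z)=\Re\log\frac{b_j^{-1}\circ z}{\zeta}\in X_\R .
\]
On $\T$ it equals $\log|b_j^{-1}\circ z|$. Let $\mathscr T(v,\bm a,f,\varepsilon)$ be the class of $(\Theta_j(z_j(2L)))_j$ in $(X_\R/\R)^N$. Then $\mathscr T(0,\bm b,p,0)=0$.

We compute $\partial_v\mathscr T$ at this point. Let $\xi_j$ be the variation of $z_j$ in the direction $v$, and put $\nu_j=\zeta x_j'$. On $\T$, with $p'=\partial_yp(t,x_j)$, we have
\[
\partial_t\bar\xi_j=p'\xi_j+(Q[t,\bm x]v)\circ x_j,\qquad \partial_t\bar\nu_j=-p'\nu_j .
\]
The terms containing $p'$ cancel in the derivative of $\RE(\nu_j\bar\xi_j)$. Since $\xi_j(0)=0$, formula \eqref{Lambda} gives
\[
\Re\big(\zeta b_j'\,\xi_j(2L)^\sharp\big)=(\Lambda[\bm x]v)_j .
\]
Put $\varrho_j=b_j'(b_j')^\sharp$, which is invertible in $X_\R$ and equals $|b_j'|^2$ on $\T$. Then
\[
D\Theta_j(b_j)\,\xi_j(2L)=\Re\frac{\xi_j(2L)}{\zeta b_j'}=\frac{(\Lambda[\bm x]v)_j}{\varrho_j}.
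\]
As each $\varrho_j$ has positive mean, $\bm h\mapsto(h_j/\varrho_j)_j$ is an isomorphism from $Y$ onto $(X_\R/\R)^N$. By Proposition~\ref{prop:lin}, $\partial_v\mathscr T$ is surjective with finite-dimensional kernel.

Restrict $v$ to a closed complement of this kernel. The implicit function theorem gives a solution $v$ of $\mathscr T=0$ for every $(\bm a,f,\varepsilon)$ near $(\bm b,p,0)$, and $v\to0$ as the parameters tend to this point. We shrink the neighborhood so that $\bm z$ stays $\delta/4$-close to $\bm x$ in $C^k(\T)$.

\medskip\noindent\textbf{Return to the Euler equations.}
In $p$, replace each monomial $y^n$ and $\ii y^n$ by an approximation from Lemma~\ref{lem:runge}. This gives an $f$ in the above neighborhood that is a finite sum of elements of $\cR$ with real coefficients in $C_c^\infty((0,2L))$. Fix this $f$, take $\varepsilon_0$ small, and set $\varepsilon=T_0/2L$.

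The right-hand side of \eqref{ode} is now smooth in $t$, and so is its solution. Let $u(t)$ be the field whose complex velocity is
\[
d[s,\bm z(s)]+\frac1\varepsilon\big(f(s)+Q[s,\bm z(s)]v\big),\qquad s=t/\varepsilon .
\]
The second term is admissible. So $u$ solves \eqref{divcurl} for the system $\bm\gamma(\bm z(t/\varepsilon))$, with $g=u\cdot n$. This function is smooth, has zero mean, is supported in $\overline{\Sigma_*}$, and vanishes near $t=0$ and $t=T_0$. On $\T$, equation \eqref{ode} says that $\bm z(t/\varepsilon)$ satisfies \eqref{motion}.

Finally, $\mathscr T=0$ means that $|b_j^{-1}\circ z_j(2L)|$ equals a constant $\rho_j$ on $\T$. The final Jordan curve is contained in $b_j(\rho_j\T)$, and hence equal to it. The area enclosed by $b_j(\rho\T)$ is strictly increasing in $\rho$. By incompressibility, the final area is $|D(a_j)|=|D(b_j)|$. Therefore $\rho_j=1$.
\end{proof}

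\subsection{Proof of the theorem}

We reparametrize $\bm z^\circ$ by smooth families of diffeomorphisms of $\T$, so that it is positively oriented and $\bm z^\circ(0)$, $\bm z^\circ(T)$ are analytic maps. This changes $C^k$ distances by a bounded factor. It is thus enough to obtain an error of at most $4\delta$.

Let $P_n$ be the truncation of Fourier series at order $n$. Put
\[
b_j(t)=\lambda_j(t)\Big(P_nz_j^\circ(t)+\big(1-\tfrac tT\big)(1-P_n)z_j^\circ(0)+\tfrac tT(1-P_n)z_j^\circ(T)\Big),
\]
where $\lambda_j(t)>0$ restores the area. For large $n$, the path $\bm b(t)$ parametrizes contour systems, has the same endpoints as $\bm z^\circ$, and is $\delta$-close to it in $C^k(\T)$. It is continuous with values in $\cH_r^N$ for some $r>1$. Choose $R\in(1,r)$ so close to $1$ that, for every $t$, the maps $b_j(t)$ are conformal, with disjoint images contained in $\Omega$.

For each $t$, there is a smooth Jordan domain $U\Subset\tO$ that contains all the $\hD(b_j(t))$ and meets $B$. It is obtained by joining the outermost ones to a small disc in $B$ by disjoint arcs and thickening. By compactness, we can divide $[0,T]$ into finitely many intervals $[t',t'']$, on each of which a single $U$ serves and $\bm b$ varies by less than $\delta$ in $C^k(\T)$. On such an interval, $\bm b$ is a path of thin states.

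Let $\varepsilon_0$ be given by Proposition~\ref{prop:local} for the target $\bm b(t'')$. Apply Proposition~\ref{prop:track} to $\bm b|_{[t',t'']}$, and replace the polynomial by a field $f$ with values in $\cR$, as above. Solve \eqref{ode} from $\bm b(t')$, with $v=0$, the zero screen and small $\varepsilon>0$. By continuous dependence, the solution is uniformly as close as we wish to this path in $X^N$. After rescaling time, we obtain a control of duration less than $t''-t'$ that leads to a state $\bm a$ with $\|\bm a-\bm b(t'')\|<\varepsilon_0$. This state has the same areas as $\bm b(t'')$.

Divide the remaining time into equal parts shorter than $\varepsilon_0$. On the first, use Proposition~\ref{prop:local} to go from $\bm\gamma(\bm a)$ to $\bm\gamma(\bm b(t''))$. On each of the others, use it to go from $\bm\gamma(\bm b(t''))$ to itself. Throughout $[t',t'']$, the curves are $4\delta$-close to $\bm z^\circ(t)$ up to reparametrization.

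All these controls vanish near the ends of their intervals. After relabeling the particles at each junction, the pieces form one patch solution with one control. This proves Theorem~\ref{thm:main}.\qed

\section{The reachable set}\label{s:reach}

\begin{theorem}\label{thm:reach}
Assume \eqref{H}. Let $T>0$, and let $\bm\gamma^{\rm in}$, $\bm\gamma^{\rm en}$ be contour systems with $N$ curves, the first being analytic. There is a control whose patch solution goes from $\bm\gamma^{\rm in}$ to $\bm\gamma^{\rm en}$ in time $T$ if and only if the following hold:
\begin{enumerate}[label=(\roman*)]
\item $|D_j^{\rm in}|=|D_j^{\rm en}|$ for all $j$;
\item the two systems have the same nesting;
\item $\bm\gamma^{\rm en}$ is analytic.
\end{enumerate}
\end{theorem}

\subsection{Propagation of analyticity}

For a curve in an irrotational region, the next statement is the observation of Glass and Horsin~\cite{GH10,GH12}. When the vorticity jumps across the curve, the velocity is not analytic near it. We then use complex characteristics, a classical device for the Euler equations~\cite{BBZ}, with one coordinate on each side of the interface.

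\begin{proposition}\label{prop:analytic}
Along a patch solution, an open material arc of an interface is analytic at one time if and only if it is analytic at all times.
\end{proposition}

\begin{proof}
The equations are reversible, up to the signs of $\kappa_j$, $\mathscr C_\nu$ and $g$. So it suffices to go forward from time $0$. Let $z(0,s)$ be an analytic, regular, positively oriented parametrization of the arc, and let $z(t,s)$ be the particle trajectories.

Let $\omega^+$ and $\omega^-$ be the vorticities just outside and just inside the interface. The functions
\[
f^\pm(t,y)=\overline{u(t,y)}+\tfrac\ii2\omega^\pm\bar y
\]
are holomorphic on the respective sides. By \eqref{motion}, their boundary values are smooth, uniformly in $t$. By the Schauder estimates, they are bounded in $C^2$ up to the curve. Extend them across it as functions that are continuous in $t$ and bounded in $C^2$.

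For complex $s$ near the real axis, solve
\[
\dot\xi=\overline{f^-(t,\bar w)}+\tfrac\ii2\omega^-\xi,\qquad \dot w=f^+(t,\xi)-\tfrac\ii2\omega^+w,\qquad (\xi,w)|_{t=0}=\big(z(0,s),\overline{z(0,\bar s)}\big).
\]
The solution is $C^1$ in $s$, and equals $(z,\bar z)$ for real $s$. The linearized system is complex linear wherever $\xi$ lies on or outside the curve and $\bar w$ lies on or inside it. This holds for real $s$. Hence, for real $s$ and $\tau\to0$,
\[
\xi(t,s+\ii\tau)=z+\ii\tau\,\partial_sz+o(\tau),\qquad \bar w(t,s+\ii\tau)=z-\ii\tau\,\partial_sz+o(\tau),
\]
uniformly in $t$ and locally uniformly in $s$.

The vector $\ii\,\partial_sz$ points inward. For small $\tau<0$, it follows that $\xi$ is outside and $\bar w$ is inside at all times. The linearized system is thus complex linear along these trajectories too, so $\xi$ and $w$ are holomorphic just below the real axis. The function equal to $\xi(t,s)$ for $\IM s\le0$ and to $\overline{w(t,\bar s)}$ for $\IM s\ge0$ is continuous, and holomorphic off the axis. By Morera's theorem it is a holomorphic extension of $z(t,\cdot)$.
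\end{proof}

\subsection{Proof of the characterization}

Conditions (i) and (ii) of Theorem~\ref{thm:reach} are necessary by incompressibility and continuity, and (iii) is necessary by Proposition~\ref{prop:analytic}. For the converse, Theorem~\ref{thm:main} reduces the problem to finding a smooth path of contour systems with constant areas.

Apply Theorem~\ref{thm:disc} to the outermost curves in $\Omega$, then inside each of them to the next generation, and so on. By (ii), this gives a compactly supported isotopy $(\phi_t)_{0\le t\le1}$ of $\Omega$ with $\phi_0=\mathrm{id}$ and $\phi_1(D_j^{\rm in})=D_j^{\rm en}$. Define positive densities $m_t$ by
\[
m_t\dd x=(\phi_t)_*\big((1-t)\dd x+t\,\phi_1^*\mathrm dx\big).
\]
Then $m_0=m_1=1$ and $\int_\Omega m_t=|\Omega|$. By (i), the set $\phi_t(D_j^{\rm in})$ has mass $|D_j^{\rm in}|$ for the density $m_t$.

Following Moser~\cite{Mo}, solve $\Delta\psi_t=m_t-1$ with $\partial_n\psi_t=0$. For fixed $t$, let $\Psi_t$ be the flow from $s=0$ to $s=1$ of the field $\nabla\psi_t/((1-s)m_t+s)$. It is a diffeomorphism of $\overline\Omega$, smooth in $t$, that carries $m_t\dd x$ to $\mathrm dx$. Moreover $\Psi_0=\Psi_1=\mathrm{id}$. After rescaling time, $\Psi_t\circ\phi_t(\bm\gamma^{\rm in})$ is the required path.\qed

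\begin{example}
Let $\Omega$ be a disc and let $\gamma_1,\dots,\gamma_N$ be analytic curves with $1\prec2\prec\dots\prec N$. In any time, and from any boundary arc, they can be turned exactly into circles concentric with $\Omega$. The resulting radial vortex is a steady solution, so it persists forever once the control has stopped.
\end{example}

\begin{remark}
The proof gives no useful bound on the size of the control. It does not cover curves that surround a hole of $\Omega$, or vorticities that are not piecewise constant. For a nonanalytic initial system, Proposition~\ref{prop:analytic} gives a necessary condition, but we do not determine the reachable set.
\end{remark}

\appendix
\section{Technical results}\label{s:app}

We state here the classical theorems used above. The polynomial hull of a compact set $K\subset\C^2$ is the set $\widehat K$ of points $x$ such that $|P(x)|\le\max_K|P|$ for every holomorphic polynomial $P$. The set $K$ is polynomially convex if $\widehat K=K$.

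\begin{theorem}[Stolzenberg~\cite{Stz}; see also~\cite{St}]\label{thm:stolz}
If $\Gamma\subset\C^2$ is a finite union of smooth closed curves, then $\widehat\Gamma\setminus\Gamma$ is either empty or an analytic subset of $\C^2\setminus\Gamma$ of pure dimension one.
\end{theorem}

\begin{theorem}[Oka--Weil; see~\cite{St}]\label{thm:ow}
A polynomially convex compact set $K$ has a basis of polynomially convex compact neighborhoods. Every function holomorphic near $K$ is a uniform limit of polynomials on $K$.
\end{theorem}

\begin{theorem}[Walsh~\cite{Wa}]\label{thm:walsh}
Real harmonic polynomials are uniformly dense in the real continuous functions on any Jordan curve in $\C$.
\end{theorem}

\begin{theorem}[Averaging~\cite{KJ,Liu}]\label{thm:lie}
Let $V_\nu,V_\nu'$ be smooth vector fields on $\R^d$, and let $c_\nu\in C^\infty([0,L];\R)$, for $1\le\nu\le\nu_0$. Suppose that the solutions of $\dot x=\sum_\nu c_\nu(t)[V_\nu,V_\nu'](x)$ starting in a compact set $K$ exist on $[0,L]$, where $[V,V']=DV'\,V-DV\,V'$. Then they are the limits as $n\to\infty$, uniformly on $[0,L]\times K$, of the solutions of
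\[
\dot x=\sum_\nu\sqrt{2n\nu}\,\big(c_\nu(t)\cos(n\nu t)V_\nu(x)+\sin(n\nu t)V_\nu'(x)\big)
\]
with the same initial data.
\end{theorem}

\begin{theorem}[Carath\'eodory; see~\cite{Po}]\label{thm:kernel}
Let $G_n$ and $G$ be bounded simply connected domains containing $y_0$. Suppose that each point of $G$ has a neighborhood contained in $G_n$ for large $n$, and that each point of $\partial G$ is a limit of points of $\partial G_n$. Then the Riemann maps of $\mathbb D$ onto $G_n$, sending $0$ to $y_0$ with positive derivative, converge locally uniformly to that of $G$.
\end{theorem}

\begin{theorem}[Disc theorem; see~{\cite[Chapter 8]{Hi}}]\label{thm:disc}
In a connected planar open set, any two orientation-preserving smooth embeddings of a finite disjoint union of closed discs are related by a compactly supported smooth ambient isotopy.
\end{theorem}

\end{document}
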